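\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\D{\mathcal D}
\def\eps{\epsilon}
\def\vp{\varphi}
\def\bs{\backslash}
\def\up{{\uparrow}}
\def\tQ{\widetilde{\Q}}
\def\tZ{\widetilde{\Z}}
\def\ho{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{The concordance classification of boundary links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when two boundary links of odd dimension at least three are concordant. The endomorphisms of the free group that send every generator to a conjugate of itself act on the Witt group of Seifert matrices. We show that two boundary links are concordant if and only if their Seifert classes are the images of a single class under two such endomorphisms. Every concordance class of boundary links contains exactly one reduced boundary concordance class, from which all the others are obtained. For links in $S^3$ the condition is necessary.
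\end{abstract}
\maketitle

\section{Introduction}

By a link of dimension $n$ we mean an oriented smooth submanifold of $S^{n+2}$ with $m$ ordered components, each homeomorphic to $S^n$. Two links are concordant if they cobound $m$ disjoint copies of $S^n\times[0,1]$ in $S^{n+2}\times[0,1]$. We write $C(n,m)$ for the set of concordance classes. A link whose components bound disjoint Seifert manifolds is a boundary link. Asking the same of concordances gives the set $B(n,m)$ of boundary concordance classes. This set is a point if $n$ is even \cite{CS80}, so we let $n=2q-1$ and $\eps=(-1)^q$.

Let $F$ be the free group on $t_1,\dots,t_m$. A link $L$ is a boundary link exactly when there is a map $\vp:\pi_1(S^{n+2}\setminus L)\to F$ taking some meridian of the $i$-th component to $t_i$ for all $i$. The pair $(L,\vp)$ is called an $F$-link, and $C_n(F)$ denotes the set of $F$-links modulo concordances over which $\vp$ extends. The map $\vp$ is unique up to the group $CA_m$ of automorphisms of $F$ that preserve the conjugacy class of each $t_i$.

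An $F$-link has a Seifert matrix $A=(A_{ij})$. This is an integral block matrix with $A_{ij}=-\eps A_{ji}^t$ for $i\ne j$ and with $A_{ii}+\eps A_{ii}^t$ unimodular. Such matrices modulo metabolic ones form a group $G(m,\eps)$. We call $[L,\vp]:=[A]\in G(m,\eps)$ the Seifert class.

\begin{theorem}[\cite{CS80}, \cite{Ko87}, \cite{M87}]\label{thmko}
Let $q\ge2$.
\begin{enumerate}
\item The Seifert class embeds $C_{2q-1}(F)$ in $G(m,\eps)$. For $q\ge 3$ it is onto. For $q=2$ the image is defined by the condition that the signature of each $A_{ii}+A_{ii}^t$ be divisible by $16$.
\item $B(2q-1,m)=C_{2q-1}(F)/CA_m$.
\end{enumerate}
\end{theorem}

Sheiham \cite{Sh03}, \cite{Sh06} found complete invariants for $G(m,\eps)$. Much less is known about the forgetful map
\[ B(n,m)\to C(n,m). \]
Cochran and Orr \cite{CO93} proved that it is not onto. Le Dimet \cite{LD88} described $C(n,m)$ in terms of homotopy groups and surgery groups attached to the homology localization of a wedge of circles, but these groups have resisted computation.

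Work on the fibres of the forgetful map has proceeded one invariant at a time. Levine \cite{L94}, Cha and Ko \cite{CK99} and Friedl \cite{Fr03} obtained concordance obstructions from representations that factor through $p$-groups, and Friedl computed the eta-invariants of a boundary link from its Seifert matrix. Levine \cite{L07} extended the sliceness obstruction to generic unitary representations. Harvey \cite{H08} treated $L^2$-signatures, and Cha, Livingston and Ruberman \cite{CLR08} treated Bing doubles. When two arbitrary links are compared, the eta-invariants agree only up to an unknown automorphism of a nilpotent quotient or of a closure of $F$ (cf. \cite[section 3]{Fr03}).

In this paper we determine all the fibres. Let $CE_m\supset CA_m$ be the monoid of \emph{endomorphisms} of $F$ that send each $t_i$ to a conjugate of $t_i$. Extension of scalars for Blanchfield forms gives an action $x\mapsto\psi_*x$ of $CE_m$ on $G(m,\eps)$, which extends the action of $CA_m$.

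\begin{theorem}\label{thmmain}
Let $(L_0,\vp_0)$ and $(L_1,\vp_1)$ be $F$-links of dimension $2q-1$. If $L_0$ and $L_1$ are concordant, then there exist $x\in G(m,\eps)$ and $\psi_0,\psi_1\in CE_m$ with
\[ [L_0,\vp_0]=\psi_{0*}x,\qquad [L_1,\vp_1]=\psi_{1*}x. \]
For $q\ge2$ the converse holds.
\end{theorem}

So for $q\ge3$ the concordance classes of boundary links form the set $G(m,\eps)/CE_m$, while the boundary concordance classes form $G(m,\eps)/CA_m$. For $q=1$ the converse already fails for knots, by the work of Casson and Gordon.

There is also a normal form. Call $x\in G(m,\eps)$ \emph{reduced} if $x=\psi_*x'$ with $\psi\in CE_m$ implies $x'\in CA_m\cdot x$.

\begin{theorem}\label{thmreduced}
Let $q\ge2$. Every boundary link $L$ of dimension $2q-1$ is concordant to a boundary link with reduced Seifert class $x$, and the latter is unique up to boundary concordance. A boundary link is concordant to $L$ if and only if its Seifert class lies in $CE_m\cdot x$.
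\end{theorem}

The simplest fibre, $x=0$, is the subject of the question recalled in \cite{Fr03}, whether slice boundary links are boundary slice. The main difficulty lies in the other fibres.

Here is the idea of the proof. The group of a concordance has a parafree quotient $G$, which contains one copy of $F$ for each end. We show that torsion $\Q G$-modules form an abelian category of finite length, and deduce that the anisotropic parts of the two Blanchfield forms become isometric over $G$. The two copies of $F$ may have little in common. We therefore descend from $G$ to the second copy through a finite chain of subgroups, carrying the first copy along. At each step the only possible obstruction turns out to be a pair of homeomorphic surfaces with the same boundary, and we exchange one for the other.

The finiteness statement rests on Kielak's virtual fibring theorem \cite{Ki20}. On the way we need that finitely generated parafree groups are virtually free-by-cyclic. Fisher and Klinge \cite{FK24} derived this from Baumslag's strong parafree conjecture. We do not assume that conjecture, and we include a full proof.

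Section \ref{sectorsion} develops the module theory, and section \ref{secblanchfield} applies it to a concordance. In section \ref{secclass} we state the descent theorem and deduce theorems \ref{thmmain} and \ref{thmreduced}. Section \ref{secexamples} works out a family of examples. The last two sections contain the proofs of the descent theorem and of the finiteness statement.

\section{Torsion modules over parafree groups}\label{sectorsion}

Modules are right modules, and we change sides using $g\mapsto g^{-1}$. The coefficient field $k$ is $\Q$ unless we say otherwise. Tensor products over $k$ carry the diagonal action. We write $N\up G$ for an induced module and $N^\vee:=\Ext^1_{kG}(N,kG)$. Following Cohn, we call $N$ \emph{bound} if $\Hom_{kG}(N,kG)=0$.

For a $G$-set $Y$ let $\widetilde k[Y]$ be the kernel of the augmentation $k[Y]\to k$. For $H\subset G$ put $T(H,G):=\tQ[H\bs G]$. Recall that $H_j(G;\tZ[H\bs G])=H_{j+1}(G,H;\Z)$.

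\subsection{Gradings}
A $G$-set is \emph{malnormal} if no $g\ne1$ fixes two of its points. A \emph{grading} of a module $N$ by a $G$-set $Y$ is a decomposition $N=\bigoplus_{y\in Y}N_y$ with $N_yg=N_{yg}$. We denote the projections by $e_y$. A module graded by $H\bs G$ is the same as a module induced from $H$.

\begin{lemma}\label{lemgrading}
Let $Y,Y'$ be malnormal $G$-sets and let $N$ be a bound $kG$-module graded by $Y$, with $k$ any field.
\begin{enumerate}
\item $N_y=0$ if $y$ has trivial stabilizer.
\item Every homomorphism $f$ from $N$ to a $Y$-graded module preserves the grading. In particular the grading is unique.
\item If $N$ is also graded by $Y'$, then $N=\bigoplus_{y,y'}N_y\cap N_{y'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A module graded by a free $G$-set is free. This gives (1). It also shows that the homomorphisms
\[ n\mapsto(e_zfe_yn)_{y\ne z},\qquad n\mapsto(e_ze_{y'}e_yn)_{y\ne z,\,y'} \]
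have free targets. So they vanish, which gives (2) and (3).
\end{proof}

A subspace $U\subset\tQ[Y]$ is \emph{spanned by differences} if it is spanned by elements $y-y'$. Then $U=\bigoplus\tQ[\Omega]$, where $\Omega$ runs over the classes of the equivalence relation $y-y'\in U$.

\begin{lemma}\label{lemcoideal}
Let $U$ be a subspace of $T=\tQ[Y]$. Then $y\mapsto y\otimes y$ induces a map $\delta:U\to T/U\otimes T/U$.
\begin{enumerate}
\item If $\delta=0$, then $U$ is spanned by differences.
\item If $Y$ is a malnormal $G$-set and $U$ is a bound direct summand of $T$, then $\delta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $U$ in $(\Q[Y]/U)^{\otimes2}$ is killed by the augmentation of either factor, so it lies in $T/U\otimes T/U$.

If $\delta=0$, the functions on $Y$ that annihilate $U$ form an algebra with unit. On the finite support of any $u\in U$, this algebra contains the indicator function of each equivalence class. So the coefficients of $u$ sum to zero on each class, which proves (1).

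In (2), $T/U\otimes T/U$ embeds in $T\otimes T$. Dropping the diagonal terms embeds $T\otimes T$ in the free module spanned by the pairs $y\ne z$.
\end{proof}

\subsection{Parafree groups}
Let $\gamma_1\supset\gamma_2\supset\cdots$ be the lower central series and $\gamma_\omega$ its intersection. We call $G$ \emph{parafree} if it is finitely generated, $\gamma_\omega G=1$, and some map from a free group to $G$ induces isomorphisms on all lower central quotients.

The graded Lie ring of a parafree group is free, so commuting nontrivial elements have proportional leading terms. Hence taking leading terms embeds the centralizer $C$ of any $g\ne1$ in $\Z$. Since conjugation preserves leading terms, $C\bs G$ is malnormal.

We call a subgroup $H\subset G$ \emph{full} if it is finitely generated and $H_1(H;\Z)\to H_1(G;\Z)$ is an isomorphism. Finitely generated nilpotent groups are Hopfian. So any map from a free group to $G$ that is an isomorphism on $H_1$ is an isomorphism on all lower central quotients, and is injective. It follows that full subgroups are parafree.

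The ring $kG$ embeds in its Hughes-free division ring $\D(G)$. A square matrix with invertible augmentation is invertible over $\D(G)$ (cf. section \ref{secfibring}). We call a $\Q G$-module \emph{torsion} if it is a direct summand of the cokernel of a square matrix that is invertible over $\D(G)$. A torsion module $N$ is bound and has a resolution of length one by finitely generated projective modules. Its dual $N^\vee$ is torsion, $N^{\vee\vee}=N$, and $N\mapsto N^\vee$ is exact on torsion modules. Induction preserves torsion modules.

A \emph{fibre} of $G$ is the kernel $K$ of an epimorphism $G_1\to\Z$, where $G_1\subset G$ has finite index. We call it \emph{good} if $K$ is free and no element of $G_1\setminus K$ normalizes a nontrivial finitely generated subgroup of $K$. The following theorem is proved in section \ref{secfibring}. Of the results in the present section, that proof uses only lemma \ref{lemfree}.

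\begin{theorem}\label{thmstructure}
Let $G$ be parafree.
\begin{enumerate}
\item Any finitely many torsion modules are finitely generated and free over $\Q K$ for some good fibre $K$. Conversely, a $\Q G$-module that is finitely generated and free over a fibre is torsion.
\item Torsion modules are closed under kernels, cokernels and extensions, and have finite length in the resulting abelian category. If $C$ is a bounded complex of finitely generated free modules and $C\otimes_{\Q G}\Q$ is acyclic, then $H_*(C)$ is torsion.
\item The trivial module $\Q$ has a resolution of length at most two by finitely generated projective modules.
\item Let $H\subset G$ be a subgroup that maps onto $H_1(G;\Z)$. Then $H$ is full if and only if $T(H,G)$ is torsion. In that case $H_2(G,H;\Z)=0$. In particular $H_2(G;\Z)=0$.
\item Let $G$ be free and $k$ any field. Then the cokernels of finitely many square matrices over $kG$ with invertible augmentation are finitely generated and free over $kK$ for some good fibre $K$.
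\end{enumerate}
\end{theorem}

A \emph{simple} module will always mean a simple object of the category of torsion modules.

\begin{lemma}\label{lemfree}
Let $K\subset G_1$ be a good fibre and $k$ any field. Let $N$ be a $kG_1$-module which over $kK$ is the direct sum of a finitely presented module and a free module. Then $N$ is free over $kK$.
\end{lemma}

\begin{proof}
Submodules of free $kK$-modules are free. Splitting off free summands, we write $N$ as the sum of a free $kK$-module and a finitely presented bound module $N_b$. The latter is the common kernel of all maps $N\to kK$, so it is $G_1$-invariant.

A free factor system is a finite set of conjugacy classes of nontrivial finitely generated subgroups $A_i$ such that $A_1*\dots*A_r$ is a free factor of $K$. Say that it carries $N_b$ if $N_b$ is graded by the malnormal $K$-set $\bigsqcup A_i\bs K$. Some system carries $N_b$, since $N_b$ is finitely presented. If two systems carry $N_b$, then by lemma \ref{lemgrading} so does the system of nontrivial intersections of their conjugates. This is a free factor system by Kurosh's theorem.

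Descending chains of free factor systems are finite, so there is a smallest system carrying $N_b$. The group $G_1$ permutes its members. As $K$ is good, it must be empty, so $N_b=0$.
\end{proof}

\subsection{Tensor products}
Call a vector \emph{periodic} if it lies in a finite-dimensional subspace that is invariant under some $g\ne1$. If $N_1\otimes N_2$ has a nonzero periodic vector, then so do $N_1$ and $N_2$. For torsion-free $G$, a periodic vector of a module graded by a malnormal set is homogeneous. In particular, $\widetilde k[Y]$ has no nonzero periodic vector if $Y$ is malnormal.

\begin{lemma}\label{lemtensor}
Let $K\subset G_1$ be a good fibre and $k$ any field. Let $N_1,N_2$ be $kG_1$-modules that are free over $kK$, and let $N\subset N_1\otimes N_2$ be a nonzero submodule that is finitely generated over $kK$. Then $N$ contains a nonzero periodic vector.
\end{lemma}

\begin{proof}
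Over $kK$ the module $N_1\otimes N_2$ is free, and so is its quotient by $N$, by lemma \ref{lemfree}. Hence $N$ is free, and there is a $kK$-linear retraction $\rho:N_1\otimes N_2\to N$.

Choose $k$-bases of $N_1$, $N_2$ and $N$ that $K$ permutes freely, and call the last one $\mathcal E$. View elements of $N_1\otimes N_2$ as matrices with finitely many nonzero entries. The rank of such a matrix is $G_1$-invariant. The positions in which elements of $N$ can have nonzero entries form finitely many $K$-orbits. So there is a constant $c$ such that each row and each column contains at most $c$ of these positions.

Let $r$ be the least rank of a nonzero element of $N$, and let $Z\subset N$ be the set of elements of rank $r$. Any $n\in Z$ has at most $rc^2$ nonzero entries. Since $n=\rho(n)$, the size of the support of $n$ in $\mathcal E$ is bounded independently of $n$.

Join two elements of $\mathcal E$ if they use a common row or column. This gives a locally finite $K$-invariant graph. The rank of $n$ is the sum of the ranks of its parts on the components of its support, so the support of $n\in Z$ is connected. Hence there are only finitely many such supports up to $K$. That is, $Z\subset\bigcup_{x\in K}Ux$, where $U$ is spanned by a finite subset of $\mathcal E$.

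Now consider the subsets of $Z$ that have finite-dimensional span and are irreducible in the Zariski topology. Each lies in a $K$-translate of one of the finitely many irreducible components of $Z\cap U$, and in only finitely many such translates. So maximal ones exist, and they form finitely many $K$-orbits. They are permuted by $G_1$, and $G_1/K$ is infinite. Thus each is stabilized by some $g\ne1$, and so is its span.
\end{proof}

\begin{corollary}\label{corcyclic}
Let $G$ be parafree, $C$ the centralizer of a nontrivial element, and $V$ a finite-dimensional $\Q C$-module. Then every nonzero torsion submodule of $V\up G$ meets $V$ nontrivially.
\end{corollary}

\begin{proof}
The map $n\mapsto\sum_y e_yn\otimes y$ embeds $V\up G$ in $(V\up G)\otimes\Q[C\bs G]$, and both factors are torsion. So the submodule contains a nonzero periodic vector, and this vector is homogeneous.
\end{proof}

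Part (2) of the next result is an analogue of Mackey's irreducibility criterion.

\begin{proposition}\label{propfull}
Let $H$ be a full subgroup of a parafree group $G$, and let $Y=H\bs G$.
\begin{enumerate}
\item $Y$ is malnormal.
\item Every torsion submodule of a $Y$-graded torsion module is graded.
\item Every simple submodule of $T(H,G)$ equals $T(H,H')\up G$ for a full subgroup $H'\supset H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $T=T(H,G)$. A submodule of $T$ that is spanned by differences has the form $T(H,H')\up G$, with quotient $T(H',G)$. If the submodule is torsion, then $H'$ is full by theorem \ref{thmstructure}(4).

(1) Suppose that $g\ne1$ fixes two points. Let $C$ be its centralizer and $\Omega$ the union of the $C$-orbits of the two points. This is a finite set; put $V=\tZ[\Omega]$. The map $V\up G\to\tZ[Y]$ is injective by corollary \ref{corcyclic}, and its image is spanned by differences. So we get an exact sequence
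\[ 0\to V\up G\to\tZ[H\bs G]\to\tZ[H'\bs G]\to0 \]
with $H'$ full. Since $H_2(G,H';\Z)=H_1(G,H;\Z)=0$, it follows that $H_0(C;V)=0$. This forces $\Omega$ to be a single orbit whose stabilizer maps onto $H_1(C)=C$. So $\Omega$ is a point, a contradiction.

(2) Let $N'\subset N$ be the two modules. The map $n\mapsto\sum_ye_yn\otimes y$ sends $N'$ into $(N/N')\otimes T$. By (1), $T$ has no nonzero periodic vector, so this map vanishes by lemma \ref{lemtensor}. Thus $e_yN'\subset N'$.

(3) Let $N\subset T$ be simple, and consider $\delta:N\to T/N\otimes T/N$. Its image is finitely generated and free over a suitable good fibre, hence torsion. So $\delta$ is zero or injective. If it were injective, $N\subset T$ would have a nonzero periodic vector. Hence $\delta=0$, and lemma \ref{lemcoideal} applies.
\end{proof}

\section{Blanchfield forms as link concordance invariants}\label{secblanchfield}

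A \emph{link module} over $\Z F$ or $\Q F$ is the cokernel of a square matrix whose augmentation is invertible over $\Z$ or $\Q$, respectively. A \emph{form} on a module $B$ is an isomorphism $\theta:B\to B^\vee$ with $\theta^\vee=\pm\theta$, the sign being fixed by $q$. Forms over $F$ are understood to be defined on link modules. A rational form is \emph{anisotropic} if it vanishes on no nonzero torsion submodule. Torsion submodules and quotients of rational link modules are link modules, by an Euler characteristic count.

Let $M_L$ be the result of zero-framed surgery on an $F$-link $L$. Then $H_j(M_L;\Q F)$ is a link module for $1\le j\le 2q-1$ (cf. \cite[section 4]{L07}). Poincar\'e duality gives the rational Blanchfield form on $H_q(M_L;\Q F)$. We use the following facts from \cite{Du86}, \cite{Fa91}, \cite[theorem 4.2]{CO94} and \cite{Sh06}.
\begin{itemize}
\item The covering construction identifies $G(m,\eps)$ with the Witt group of integral forms, and this injects into the Witt group of rational forms. The Seifert class of an $F$-link maps to the class of its Blanchfield form.
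\item A rational Witt class has an anisotropic representative, which is unique up to isometry.
\item For a class in $G(m,\eps)$, this representative is the rationalization of an integral form.
\end{itemize}
For the last point, take a Seifert matrix of least size in the class. It is rationally anisotropic, so its Seifert module is a sum of self-dual simple modules. None of these is primitive. The covering construction is the quotient functor by the primitive modules \cite{Sh06}, so it creates no new submodules.

For $\psi\in CE_m$, extension of scalars along $\psi$ defines the map $\psi_*$ of the introduction. Note that $\psi$ is injective with full image. By proposition \ref{propfull}(2), induction from a full subgroup preserves anisotropic forms. In particular $\psi_*$ is injective on $G(m,\eps)$.

\begin{proposition}\label{propisometry}
Let $(L_0,\vp_0)$, $(L_1,\vp_1)$ be $F$-links, and let $B_0,B_1$ be the anisotropic forms representing their Seifert classes. Let $W$ be obtained by surgery on a concordance between $L_0$ and $L_1$, and put $G=\pi_1(W)/\gamma_\omega$. Then $G$ is parafree, and $\pi_1(M_{L_i})\to G$ factors as $f_i\circ\vp_i$, where $f_i:F\to G$ is an embedding with full image. The elements $f_0(t_j)$ and $f_1(t_j)$ are conjugate, and the forms $f_{0*}B_0$ and $f_{1*}B_1$ are isometric.
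\end{proposition}

\begin{proof}
Write $M_i=M_{L_i}$. The manifold $W$ is a homology cobordism from $M_0$ to $M_1$. By Stallings' theorem \cite{St65}, both $\vp_i$ and $\pi_1(M_i)\to\pi_1(W)$ induce isomorphisms on lower central quotients. Corresponding meridians are freely homotopic in $W$. This proves everything but the last claim.

We use coefficients $\Q G$ and apply theorem \ref{thmstructure}. The modules $H_*(W,M_0)$ are torsion. So are the modules $\widetilde H_j(M_i)$ for $j\le q$, where $\widetilde H_0(M_i)=T(f_i(F),G)$. Hence $H_q(W)$ is torsion.

The module $H_{q+1}(M_i)$ is bound. Indeed it is torsion if $q>1$, and for $q=1$ it is induced from the bound module $H^1(F;\Q F)$. By the exact sequence of $(W,M_0)$, the module $H_{q+1}(W)$ is bound as well. Since $\Q G$ has global dimension at most two, the universal coefficient spectral sequence gives a natural surjection $H^{q+1}(W)\to H_q(W)^\vee$. The corresponding map for $\partial W$ is an isomorphism.

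Let $P$ be the kernel of $\iota:H_q(\partial W)\to H_q(W)$. Poincar\'e duality identifies $P$ with the image of $H^{q+1}(W)$ in $H^{q+1}(\partial W)$. Therefore
\[ \theta(P)=\operatorname{im}(\iota^\vee)=\ker\big(H_q(\partial W)^\vee\to P^\vee\big), \]
that is, $P=P^\perp$.

In an abelian category with duality, the reduction of a metabolic form by an isotropic subobject is metabolic (cf. \cite{QSS79}). So $f_{0*}B_0\oplus-f_{1*}B_1$ has a torsion submodule $P'=P'^\perp$. Both summands are anisotropic, so $P'$ meets them trivially. By duality it projects onto both. Thus $P'$ is the graph of an isometry.
\end{proof}

The following construction is a fusion in the sense of \cite{CL91}.

\begin{lemma}\label{lemrealize}
Let $(L,\vp)$ be an $F$-link and $\psi\in CE_m$. Then there is an $F$-link $(L',\vp')$ such that $L'$ is concordant to $L$ and $[L',\vp']=\psi_*[L,\vp]$.
\end{lemma}

\begin{proof}
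Write $\psi(t_j)=w_j^{-1}t_jw_j$, and choose meridians $\mu_j$ with $\vp(\mu_j)=t_j$. Add a distant trivial link with meridians $s_1,\dots,s_m$. Band its $j$-th component to the $j$-th component of $L$, along an arc chosen so that the band imposes the relation $\mu_j=w_j(s)^{-1}s_jw_j(s)$. The births and bands form a ribbon concordance from $L$ to a link $L'$. Its group is obtained from the group of $L$ by adding these generators and relations.

So $\psi\circ\vp$ extends over the concordance by $s_j\mapsto t_j$. The group of $L'$ surjects onto the group of the concordance, hence the extension restricts to an $F$-structure $\vp'$ on $L'$. By Stallings' theorem, proposition \ref{propisometry} applies with $G=F$, $f_0=\psi$ and $f_1=\mathrm{id}$.
\end{proof}

\section{The classification}\label{secclass}

The following descent theorem is proved in section \ref{secdescent}.

\begin{theorem}\label{thmdescent}
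Let $G$ be parafree. Let $f_0,f_1:F\to G$ be embeddings with full image such that $f_0(t_j)$ is conjugate to $f_1(t_j)$ for all $j$. Let $B_0,B_1$ be rational forms over $F$ with $f_{0*}B_0\cong f_{1*}B_1$. Then there exist a rational form $B$ over $F$ and $\psi_0,\psi_1\in CE_m$ with $\psi_{i*}B\cong B_i$.
\end{theorem}

\subsection{Integrality}

\begin{lemma}\label{lemintegral}
Let $B$ be a rational form and $\psi\in CE_m$. If $\psi_*B$ is the rationalization of an integral form, then so is $B$.
\end{lemma}

\begin{proof}
Put $Y=\psi(F)\bs F$, and let $N$ be the integral link module. It has no $\Z$-torsion, since its presentation matrix is injective modulo every prime. So $N\subset N_\Q=\psi_*B$. We claim that $N$ is graded by $Y$, that is, that the map
\[ N\to(N_\Q/N)\otimes_\Z\tZ[Y],\qquad n\mapsto\sum_ye_yn\otimes y, \]
vanishes. This map has finite order because $N$ is finitely generated. If it is nonzero, some multiple has prime order $p$ and gives a nonzero map
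\[ N/p\to N/p\otimes\widetilde{\mathbb F}_p[Y]. \]
The module $\widetilde{\mathbb F}_p[Y]$ is presented by the Fox Jacobian of $\psi$, whose augmentation is the identity. By theorem \ref{thmstructure}(5) and lemma \ref{lemtensor}, it has a nonzero periodic vector. This contradicts the malnormality of $Y$.

So $N$ is induced from $N'=N\cap B$. The $\Z F$-module $N'$ is finitely presented of projective dimension at most one, and $H_*(F;N')=0$, because the same holds for $N$. Finitely generated projective $\Z F$-modules are free \cite{B64}, so $N'$ is a link module. The isomorphism $N\to N^\vee$ preserves the gradings, so it restricts to an isomorphism $N'\to N'^\vee$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmmain}]
Suppose that $L_0$ and $L_1$ are concordant. Proposition \ref{propisometry} and theorem \ref{thmdescent} give a rational form $B$ with $\psi_{i*}B\cong B_i$. The form $B_0$ is the rationalization of an integral form. By lemma \ref{lemintegral}, $B$ defines a class $x\in G(m,\eps)$. Then $\psi_{i*}x=[L_i,\vp_i]$, since this holds rationally.

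Conversely let $q\ge2$ and $[L_i,\vp_i]=\psi_{i*}x$. We claim that $x$ is the Seifert class of an $F$-link $L$. Only the case $q=2$ needs an argument. The Witt class of the $j$-th diagonal block is obtained by extending scalars along the map $F\to\Z$ that kills all generators but $t_j$. This map does not change under composition with $\psi_0$. So $x$ satisfies the signature condition of theorem \ref{thmko}.

By lemma \ref{lemrealize}, $L$ is concordant to an $F$-link with Seifert class $[L_i,\vp_i]$. That link is concordant to $L_i$ by theorem \ref{thmko}.
\end{proof}

\subsection{Reduced classes}
Let $B$ be a rational link module. Say that a subspace $V\subset B$ \emph{presents} $B$ if $B$ is the quotient of the free module on $V$ by the relations $vs\otimes1=v\otimes s$, where $s=t_j^{\pm1}$ and $v,vs\in V$. The next lemma is a variant of Farber's minimal lattice \cite{Fa91}.

\begin{lemma}\label{lemlattice}
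Let $V$ be a subspace of least dimension that presents $B$. Then $V$ is a graded subspace for every grading of $B$.
\end{lemma}

\begin{proof}
Since $B$ is finitely presented, $V$ is finite-dimensional. Put $V_s=V\cap Vs$. These $2m$ subspaces span $V$, because a functional killing them all would give a map $B\to\Q F$.

Fix $s$ and let $V'=\sum_{s'\ne s}V_{s'}$. Then $V=V'\oplus C$ with $C\subset V_s$ and $Cs^{-1}\subset V_{s^{-1}}\subset V'$. Eliminating the generators in $C$ shows that $V'$ presents $B$. So $V=V'$, and therefore $V\subset\sum_{s'\ne s}Vs'$ for every $s$.

Let $B_s$ be the sum of the spaces $Vg$ over all reduced words $g$ that do not end in $s$. By what we just showed, the words of length at least $r$ suffice, for any $r$. For large $r$ we may then replace $V$ by a finite-dimensional graded subspace containing it without changing the sum. So $B_s$ is graded.

By the presentation, the vector space $B/V$ is the direct sum over $s$ of the images of $\sum_gVg$, where $g$ runs over the words ending in $s$. Hence $V=\bigcap_sB_s$.
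\end{proof}

\begin{proposition}\label{propreduced}
Every $x\in G(m,\eps)$ has the form $\psi_*x'$ with $x'$ reduced.
\end{proposition}

\begin{proof}
Let $B$ be the anisotropic form of $x$, and take $V$ as in lemma \ref{lemlattice}. Whenever $x=\psi_*x'$, the form $B$ is induced from the anisotropic form of $x'$. So $B$ and $V$ are graded by $Y=\psi(F)\bs F$.

Let $\Gamma_\psi$ be the following subgraph of the Schreier graph of $Y$. It has the vertices $y$ with $V_y\ne0$ and the edges $y\to yt_j$ with $V_yt_j\cap V\ne0$. In addition it has the $m$ loops at the fixed points of the $t_j$. So it has at most $\dim V+m$ vertices.

The fundamental groups $H_\beta$ of its components form a free factor system of $\psi(F)$. Their total rank is $m$ because of the loops, so $\psi(F)$ is the free product of suitable conjugates of the $H_\beta$. Since $V$ presents $B$, the grading by $Y$ refines to a grading by the malnormal $F$-set $\bigsqcup H_\beta\bs F$. By lemma \ref{lemgrading}, the form $B$ is induced from uniquely determined forms over the $H_\beta$. We recover $x'$ by inducing these forms to the free product, in which the $m$ loops mark the conjugacy classes of the generators. Thus the labelled graph $\Gamma_\psi$ determines $x'$ up to $CA_m$.

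Choose $\psi$ and $x'$ such that $\Gamma_\psi$ has as many vertices as possible. If $x'=\chi_*x''$, there is a label-preserving surjection $\Gamma_{\psi\chi}\to\Gamma_\psi$. It is bijective on vertices, hence an isomorphism. So $x''\in CA_m\cdot x'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmreduced}]
Write $[L,\vp]=\psi_*x$ with $x$ reduced. As in the proof of theorem \ref{thmmain}, $x$ is the class of a link concordant to $L$. By that theorem and the definition of reduced, the classes of the $F$-links concordant to this link are exactly the elements of $CE_m\cdot x$. If $\chi_*x$ is also reduced, then $x\in CA_m\cdot\chi_*x$. The corresponding links are then boundary concordant by theorem \ref{thmko}.
\end{proof}

\section{Examples}\label{secexamples}

Let $q\ge3$. Fix a knot that is not slice, and let $V$ be the anisotropic part of its rational Blanchfield form. Let $w\in F$ be nontrivial and not a proper power. Extending scalars along $t\mapsto w$ turns the class of the knot into a class $x_w\in G(m,\eps)$. It depends only on the conjugacy class of $w$, and $\psi_*x_w=x_{\psi(w)}$.

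By corollary \ref{corcyclic}, the form $V\up F$ is anisotropic. Lemma \ref{lemgrading} now has two consequences. First, $x_w=x_{w'}$ implies that $w'$ is conjugate to $w^{\pm1}$. Second, if $x_w=\psi_*x'$, then $w$ is conjugate to some $\psi(u)$, and $x'=x_u$ because $\psi_*$ is injective. For these links, concordance thus becomes a question about words.

For instance, let $m=2$ and $w=[t_1,t_2]$. This is the algebraic model of a Bing double. The core graph of $\psi(F)$ consists of a $t_1$-loop and a $t_2$-loop joined by an arc, whose length is zero or at least two. In the second case, every immersed circle that uses both letters has length at least six. So $x_w$ is reduced. By theorem \ref{thmreduced}, the boundary links concordant to a link with class $x_w$ are precisely those with Seifert class
\[ x_{[t_1,\,vt_2v^{-1}]},\qquad v\in F. \]

\section{Proof of the descent theorem}\label{secdescent}

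The model to keep in mind is the exterior of a string link. Its top and bottom are homeomorphic surfaces with parallel boundary circles, but a homeomorphism between them need not be compatible with their inclusions into the exterior. We will find such a pair of surfaces algebraically.

\subsection{Block decompositions}
A \emph{block decomposition} of a $G$-set $Y$ is an invariant family of subsets $\Omega$, each with at least two points, such that $\tQ[Y]=\bigoplus\tQ[\Omega]$. Equivalently, the incidence graph of points and blocks is a tree. So the same decomposition holds over $\Z$.

The first step in the next proof is a linear version of Kropholler's argument for splittings over subgroups of a malnormal subgroup \cite{Kr93}.

\begin{lemma}\label{lemblocks}
Let $Y$ be a malnormal $G$-set such that $T=\tQ[Y]$ is bound. Let $\iota:T\to Q$ be a homomorphism to a $Y$-graded module. Then there is a block decomposition such that $\iota$ extends to a grading-preserving homomorphism $\bigoplus\Q[\Omega]\to Q$.
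\end{lemma}

\begin{proof}
Put $f_y(x)=e_y\iota(y-x)$. Then $e_y\iota(x-x')=f_y(x')-f_y(x)$. In particular, for given $x,x'$ we have $f_y(x)=f_y(x')$ for almost all $y$. For $y\ne z$ let
\[ \kappa_{y,z}(x)=\big(f_y(x)-f_y(z)\big)\otimes\big(f_z(x)-f_z(y)\big)\in Q_y\otimes Q_z. \]
The difference $\kappa_{y,z}(x)-\kappa_{y,z}(x')$ equals
\[ \big(f_y(x)-f_y(x')\big)\otimes\big(f_z(x)-f_z(y)\big)+\big(f_y(x')-f_y(z)\big)\otimes\big(f_z(x)-f_z(x')\big), \]
which vanishes for almost all pairs $(y,z)$. So $\kappa$ defines a homomorphism from $T$ to the free module $\bigoplus_{y\ne z}Q_y\otimes Q_z$, and this must be zero. Since $\kappa_{y,z}(y)=0$, we get for all $x$ and all $y\ne z$ that
\begin{equation}\label{eqnested}
f_y(x)=f_y(z)\quad\text{or}\quad f_z(x)=f_z(y).
\end{equation}

Say that $y$ separates $x$ from $x'$ if $y\ne x,x'$ and $f_y(x)\ne f_y(x')$. Join two points by an edge if nothing separates them. We claim that this graph is connected.

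Suppose that $y$ separates $x$ from $x'$, and that $z$ separates $x$ from $y$. By \eqref{eqnested}, $f_y(z)=f_y(x)\ne f_y(x')$. So $z\ne x'$, and \eqref{eqnested} applied to $x'$ gives $f_z(x')=f_z(y)\ne f_z(x)$. Thus $z$ separates $x$ from $x'$. It follows that the pairs $(x,y)$ and $(y,x')$ have fewer separating points than $(x,x')$, and the claim follows by induction.

Let the $\Omega$ be the vertex sets of the blocks of this graph, that is, of its maximal connected subgraphs without a cut vertex. They form a block decomposition. The function $f_y$ is constant on each component of the graph with $y$ removed. So no point separates two points of the same block. The extension sends $x\in\Omega$ to $f_x(x')$, for any other point $x'\in\Omega$.
\end{proof}

\subsection{Recognizing surfaces}
The next lemma is a rational version, for free groups, of the theorem of Eckmann and M\"uller \cite{EM80}.

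\begin{lemma}\label{lemsurface}
Let $\Sigma$ be a finitely generated free group and $\Omega$ a $\Sigma$-set. Let $E\subset\Omega$ be the set of points with nontrivial stabilizer. Suppose that
\[ H_1(\Sigma;\tQ[\Omega]\otimes Q)\cong H^0(\Sigma;Q) \]
naturally in the $\Q\Sigma$-module $Q$. Then $\Sigma=\pi_1(S)$ for a compact orientable surface $S$, in such a way that $E$ is the $\Sigma$-set of boundary components of the universal cover.
\end{lemma}

\begin{proof}
Let $\Sigma_e$ be the stabilizers of representatives of the orbits in $E$. The left side is the kernel of $\bigoplus H_1(\Sigma_e;Q)\to H_1(\Sigma;Q)$. Taking $Q=\Q$ shows that $E$ is nonempty, that it has finitely many orbits, and that the $\Sigma_e$ have finite rank.

So $\Delta=\tQ[E]$ has a finitely generated free resolution $0\to P_1\to P_0\to\Delta\to0$. The left side equals $\Hom(\Delta^\vee,Q)$, hence $\Delta^\vee\cong\Q$. This gives an exact sequence
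\[ 0\to\Hom(\Delta,\Q\Sigma)\to P_0^*\to P_1^*\to\Q\to0. \]
By Euler characteristics, the free module on the left has rank $\sum_e\chi(\Sigma_e)\le0$. Hence $\Delta$ is bound and every $\Sigma_e$ is cyclic.

Choose a basis of $\Sigma$ that minimizes the total cyclic length of generators of the $\Sigma_e$. Every point of $E$ gives an oriented axis in the Cayley tree. The Whitehead graph $\Gamma$ at a vertex $v$ of the tree has a vertex for each direction at $v$, and an edge for each point of $E$ whose axis passes through $v$.

The graph $\Gamma$ is connected. Otherwise, the indicator function of the axes that lie in the branches belonging to one component would define a nonzero map $\Delta\to\Q\Sigma$. By Whitehead's lemma (cf. \cite{St99}), a connected Whitehead graph with a cut vertex allows a reduction of length. So $\Gamma$ has no cut vertex.

Now let $Q$ be the module of all functions $\Sigma\to\Q$. The right side is one-dimensional. The left side is the space of weightings of the axes whose signed sum over every edge of the tree is zero. Every $1$-cycle of $\Gamma$ extends to such a weighting. Indeed, we can extend outwards one vertex at a time, because the Whitehead graph at the new vertex stays connected when the incoming direction is removed. Hence $b_1(\Gamma)\le1$.

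The graph $\Gamma$ is not a single edge, since $\Delta\ne0$. So it is a circle. Therefore the mapping cylinder of the map from the circles $K(\Sigma_e,1)$ to the rose is a surface $S$. It is orientable because $H_2(S,\partial S;\Q)=H_1(\Sigma;\Delta)\ne0$.
\end{proof}

\subsection{One step of the descent}
For a $G$-set $Y$, let $Y\ho G$ be the homotopy quotient. It is the disjoint union of the classifying spaces of the stabilizers, one for each orbit.

Let $F$ and $H$ be full subgroups of a parafree group $G$, with $F$ free. Put $Y_0=F\bs G$ and $Y_1=H\bs G$. Let $X$ be the union of the non-contractible components of $(Y_0\times Y_1)\ho G$. Their fundamental groups are the nontrivial intersections $F\cap g^{-1}Hg$. The two projections give maps
\[ K(F,1)\leftarrow X\to K(H,1). \]

\begin{proposition}\label{propstep}
Suppose that $T(H,G)$ is simple. Then $X$ is homotopy equivalent to a finite graph, and both maps extend over a finite complex $X'\supset X$ such that $H_1(X';\Z)\to H_1(F;\Z)$ is injective.
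\end{proposition}

\begin{proof}
Let $Z=\ker(H_1(X;\Z)\to H_1(F;\Z))=H_1(F;\tZ[Y_1])$. The components of $X$ have nontrivial free fundamental groups. So $Z$ is free abelian, and $X$ is a finite graph up to homotopy as soon as $Z$ has finite rank. If $Z=0$, take $X'=X$. From now on let $Z\ne0$.

\smallskip
\emph{Step 1: $Z$ has rank one.}
Put $T_1=T(H,G)$ and $N=T_1^\vee$. For every $\Q F$-module $Q$, Shapiro's lemma and duality give
\begin{equation}\label{eqshapiro}
H_1(F;T_1\otimes Q)\cong H_1(G;T_1\otimes(Q\up G))\cong\Hom_G(N,Q\up G).
\end{equation}
So there is a nonzero map $N\to\Q[Y_0]$. It lands in $T(F,G)$, since $\Hom_G(N,\Q)=H_2(G,H;\Q)=0$. As $N$ is simple, proposition \ref{propfull}(3) identifies $N$ with $T'\up G$, where $T'=T(F,G')$ for a full subgroup $G'\supset F$. By lemma \ref{lemgrading}(2) for $G'\bs G$, the right side of \eqref{eqshapiro} is $\Hom_{G'}(T',Q\up G')$.

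Consider any block decomposition of $F\bs G'$. Since $T'$ is indecomposable, $G'$ permutes the blocks transitively. Let $\Omega_0$ be a block containing the base point, and let $J$ be its stabilizer. Then $H_0(J;\tQ[\Omega_0])=H_0(G';T')=0$, so $J$ is transitive on $\Omega_0$. With $\Sigma_0=J\cap F$ we get
\[ \textstyle\bigoplus\Q[\Omega]=\Q[\Sigma_0\bs F]\up G'. \]
By lemma \ref{lemblocks}, every map $T'\to Q\up G'$ therefore comes from a map $\Q[\Sigma_0\bs F]\to Q$, for a suitable block decomposition. If $Q$ is the trivial module $\Q^2$, the latter map has rank at most one. So any two elements of $Z\otimes\Q$ are proportional.

\smallskip
\emph{Step 2: the finest block decomposition.}
By step 1, $T_1$ restricted to $F$ is the sum of a free module and a finitely presented module $\Delta$. So the functor \eqref{eqshapiro} is $\Hom_F(D,Q)$ for the finitely presented module $D=\Delta^\vee$. Let $\iota:T'\to D\up G'$ be the universal map. From now on $\Omega_0$, $J$ and $\Sigma_0$ refer to a block decomposition that lemma \ref{lemblocks} provides for $\iota$.

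The inclusion $T'\to\bigoplus\Q[\Omega]$ factors through $\iota$. Hence $\Q[\Sigma_0\bs F]$ is a direct summand of $D$, and $\Sigma_0$ is finitely generated.

Put $U_0=\tQ[\Omega_0]$. We claim that $U_0$ has no decomposition into two or more nonzero subspaces permuted by $J$. Suppose it had. Each subspace is a bound direct summand over its stabilizer, so it is spanned by differences by lemma \ref{lemcoideal}. We obtain a strictly finer block decomposition, with its own inclusion $\iota':T'\to\bigoplus\Q[\Omega']$. Some $y\in\Omega_0$ lies in two of the new blocks inside $\Omega_0$. Choose further points $x$ and $x'$ in these two blocks. Then $e_y\iota'(x-x')\ne0$, whereas $e_y\iota(x-x')=0$. This contradicts the universality of $\iota$.

\smallskip
\emph{Step 3: the dual block.}
Since $U_0\up G=N$, the $J$-module $U_0$ is bound and has a finitely generated projective resolution of length one. Put $U_1=U_0^\vee$. Then $U_1\up G=T_1$ and $U_1^\vee=U_0$. Duality commutes with induction, so the claim of step 2 also holds for $U_1$.

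Over $J$, the module $U_1$ is a bound direct summand of $T_1$, so it is spanned by differences. By the claim there is only one nontrivial equivalence class. That is, $U_1=\tQ[\Omega_1]$, where $\Omega_1\subset Y_1$ has stabilizer $J$ and its translates form a block decomposition of $Y_1$. As before, $J$ is transitive on $\Omega_1$. Let $\Sigma_1\subset J$ be a point stabilizer.

Neither $\Omega_0$ nor $\Omega_1$ has a nontrivial block decomposition as a $J$-set. So for $i=0,1$, the argument for \eqref{eqshapiro} and lemma \ref{lemblocks} give natural isomorphisms
\begin{equation}\label{eqduality}
H_1(\Sigma_i;U_{1-i}\otimes Q)\cong\Hom_J(U_i,Q\up J)\cong H^0(\Sigma_i;Q).
\end{equation}

\smallskip
\emph{Step 4: two surfaces.}
The group $J$ is finitely generated, since $\Sigma_0$ and $U_0$ are. Then $\Sigma_1$ is finitely generated, since $U_1$ is finitely presented. The block decompositions give
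\[ H_*(J,\Sigma_0;\Z)=H_*(G',F;\Z),\qquad H_*(J,\Sigma_1;\Z)=H_*(G,H;\Z), \]
and these groups vanish in degrees one and two. By Stallings' theorem $J$ is parafree, and both $\Sigma_i$ are full in $J$.

We show that $\Sigma_1$ is free. Its point stabilizers in $\Omega_0$ are free, so by \eqref{eqduality} the functor $H_2(\Sigma_1;Q)$ embeds in $H^0(\Sigma_1;Q)$. By theorem \ref{thmstructure}(3), the first functor is represented by $H^2(\Sigma_1;\Q\Sigma_1)$. This module is thus a quotient of the trivial module $\Q$. It is zero because $H_2(\Sigma_1;\Q)=0$. So $\Sigma_1$ has rational cohomological dimension one, and it is free by \cite{D79}.

Let $\partial$ be the union of the non-contractible components of $(\Omega_0\times\Omega_1)\ho J$. By \eqref{eqduality} and lemma \ref{lemsurface}, the map $\partial\to\Omega_i\ho J$ is, up to homotopy, the inclusion of the boundary of a compact orientable surface $S_i$. Both $H_1(S_i;\Z)$ are identified with $H_1(J;\Z)$. So the two surfaces have the same genus, and they induce the same orientation on $\partial$ up to a global sign. Hence there is a homeomorphism $S_0\to S_1$ that is the identity on $\partial$.

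\smallskip
\emph{Step 5: the complex $X'$.}
The inclusions $\Omega_i\subset Y_i$ give compatible maps $\partial\to X$, $S_0\to K(F,1)$ and $S_1\to K(H,1)$. Put
\[ X'=X\cup_\partial S_0\cong X\cup_\partial S_1. \]
The first description gives the extension to $K(F,1)$, and the second gives the extension to $K(H,1)$.

Since $J\cap F=\Sigma_0$, the module $\tZ[\Omega_1]\otimes_{\Z\Sigma_0}\Z F$ is a direct summand of $\tZ[Y_1]$ over $F$. Discarding free orbits only removes direct summands. It follows that the map $H_*(S_0,\partial)\to H_*(K(F,1),X)$ of integral homology groups is split injective. In degree two both groups are infinite cyclic, so there it is an isomorphism. The exact sequence of the triple now gives $H_2(K(F,1),X')=0$, as required.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmdescent}]
The module $T(f_1(F),G)$ has finite length. By proposition \ref{propfull}(3), there is a chain of full subgroups
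\[ f_1(F)=G^{(\ell)}\subset\dots\subset G^{(0)}=G \]
in which every $T(G^{(j+1)},G^{(j)})$ is simple. We use induction on $\ell$. If $\ell=0$, take $B=B_0$, $\psi_0=\mathrm{id}$ and $\psi_1=f_1^{-1}f_0$.

Let $\ell>0$. Identify $F$ with $f_0(F)$, put $H=G^{(1)}$, and let $B_H$ be the form induced from $B_1$ to $H$. The module $B_0\up G\cong B_H\up G$ is graded by both $Y_0$ and $Y_1$. By lemma \ref{lemgrading}, it is graded by the non-free orbits of $Y_0\times Y_1$, and the form respects this grading. So there are forms $B_\alpha$ over the fundamental groups of the components of $X$ whose induced forms sum to $B_0$ over $F$, and to $B_H$ over $H$.

Take $X'$ from proposition \ref{propstep}. Connect its components by a tree of arcs, and let $\pi$ be the resulting fundamental group. We obtain maps $\pi\to F$ and $\pi\to H$. Each $t_j$ is conjugate into $H$, so it is represented by a loop in $X$. Hence $\pi\to F$ is an isomorphism on $H_1$. By Stallings' theorem its image $F'$ is $\pi/\gamma_\omega$, and $F'$ is free of rank $m$.

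Apply Kurosh's theorem to $F'\subset\langle t_1\rangle*\dots*\langle t_m\rangle$. It shows that $F'$ has a basis consisting of $F'$-conjugates of our $m$ loops. So $F'=\psi(F)$ for some $\psi\in CE_m$. As $H$ is residually nilpotent, $\pi\to H$ factors through $F'$. This gives a map $h:F\cong F'\to H$.

The element $h(t_j)$ is conjugate to $f_1(t_j)$ in $G$, and hence in $H$ by malnormality. In particular $h$ is an embedding with full image. Let $B'$ be the sum of the forms induced from the $B_\alpha$ to $F'\cong F$. Then $\psi_*B'\cong B_0$, which shows that $B'$ is a link module, and $h_*B'\cong B_H$. The theorem now follows from the inductive hypothesis, applied to $h,f_1:F\to H$ and the forms $B'$ and $B_1$.
\end{proof}

\section{Fibring parafree groups}\label{secfibring}

In this section we prove theorem \ref{thmstructure}. Let $G$ be parafree.

\subsection{Division rings and Novikov rings}
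For a fibre $K\subset G_1$, choose $t\in G_1$ mapping to $1\in\Z$. Let $\Lambda_\pm=kK((t^{\pm1}))$ be the two Novikov rings of twisted Laurent series. The division ring $\D(G)$ exists for every field $k$ and has the following properties (\cite[theorem 1.2 and corollary 1.3]{J21}, \cite[section 2]{Fi24}).
\begin{enumerate}
\item[(a)] $\D(H)\subset\D(G)$ for $H\subset G$, and $\D(G)=kG\otimes_{kG_1}\D(G_1)$. Both $\D(G_1)$ and $\Lambda_\pm$ embed in the division ring $\D(K)((t^{\pm1}))$.
\item[(b)] The rank of a matrix over $\D(G)$ is at least its rank under any map from $kG$ to a division ring. For large $c$ it equals the rank over the Ore field $\D(G/\gamma_c)$.
\end{enumerate}
Approximating by finitely presented modules, we get from (b) that
\begin{equation}\label{eqapprox}
\dim N\otimes_{kG}\D(G)=\min_c\,\dim N\otimes_{kG}\D(G/\gamma_c)
\end{equation}
for every finitely generated module $N$.

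The group $G$ embeds in its pro-$2$ completion, which is free. So the terms of its mod $2$ derived series intersect trivially, and their abelianizations have no $2$-torsion. Thus $G$ is RFRS in the sense of Agol, and the following theorem applies.

\begin{theorem}\label{thmkielak}
Let $C$ be a bounded complex of finitely generated free $kG$-modules, where $G$ is an infinite finitely generated RFRS group.
\begin{enumerate}
\item \textup{(\cite[section 5]{Ki20} for $k=\Q$, \cite{Fi24} for all $k$.)} If $C\otimes_{kG}\D(G)$ is acyclic, then there is a fibre for which both complexes $C\otimes_{kG_1}\Lambda_\pm$ are acyclic.
\item \textup{(\cite[theorem 1.3]{HS17}.)} For any fibre with this property, $C$ is chain equivalent over $kK$ to a bounded complex of finitely generated projective modules.
\end{enumerate}
\end{theorem}

\subsection{Good fibres}
Let $k=\Q$. Fix a free full subgroup $F\subset G$ with basis $t_1,\dots,t_m$. Let $I\subset\Q G$ be the augmentation ideal, and let $P\subset I$ be the free submodule with basis $x_j=t_j-1$. Then $T:=T(F,G)=I/P$ is finitely generated and $T=TI$. So $T$ is a quotient of the cokernel of a square matrix $\sigma$ whose augmentation is the identity.

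\begin{lemma}\label{lemindep}
The map $P\otimes_{\Q G}\D(G)\to I\otimes_{\Q G}\D(G)$ is an isomorphism. If $a,b\in G$ do not commute, then $a-1$ and $b-1$ are linearly independent in this vector space.
\end{lemma}

\begin{proof}
By (b), $\sigma$ is invertible over $\D(G)$ and over each $\D(G/\gamma_c)$. So $P$ spans $I$ over each of these division rings.

Let $\Gamma=G/\gamma_c$, and let $R$ be the completion of $\Q\Gamma$ at its augmentation ideal. This is a domain containing $\Q\Gamma$, since its graded ring is an enveloping algebra. The completion of $\Q G$ is $\Q\langle\langle x_1,\dots,x_m\rangle\rangle$, and the kernel of its map to $R$ consists of series of order at least $c$. Writing $u=\sum x_j\partial_ju$ defines a homomorphism $\partial:I\to R^m$.

As $\Q\Gamma$ is an Ore domain, elements of $I$ whose images under $\partial$ are independent over $\Q\Gamma$ are independent over $\D(\Gamma)$. This applies to $x_1,\dots,x_m$. So $I$ has dimension $m$ over every $\D(G/\gamma_c)$, and \eqref{eqapprox} gives the first claim.

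Now choose $c$ such that $w=[a,b]\in\gamma_c\setminus\gamma_{c+1}$. Then $a\notin\gamma_c$. The vector $\partial(w-1)$ is nonzero, since it has a nonzero term of degree $c-1$. The map $(u_j)\mapsto\sum x_ju_j\in R$ kills it, but does not kill $\partial(a-1)$. So these two vectors are independent. Hence $I/((a-1)\Q G+(b-1)\Q G)$ has dimension at most $m-2$ over $\D(\Gamma)$. By \eqref{eqapprox}, the same holds over $\D(G)$.
\end{proof}

\begin{proposition}\label{propgood}
Let $K$ be a fibre such that $\sigma$ is invertible over $\Lambda_+$ and $\Lambda_-$. Then $K$ is good, and $T$ is finitely generated and free over $\Q K$.
\end{proposition}

\begin{proof}
The map $P\otimes_{\Q G_1}\Lambda_\pm\to I\otimes_{\Q G_1}\Lambda_\pm$ is onto by assumption. It is injective by (a) and lemma \ref{lemindep}. Write $P=\bigoplus_{j\in\Z}P_j$, where $P_j=P_0t^j$ is a free $\Q K$-module of finite rank. We obtain $G_1$-homomorphisms
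\[ \lambda_\pm:I\to P\otimes_{\Q G_1}\Lambda_\pm\subset\textstyle\prod_jP_j \]
that extend the inclusion of $P$. The components of $g\mapsto\lambda_+(g-1)$ are derivations $d_j:K\to P_j$. On any finitely generated subgroup $A\subset K$ they vanish for $j\ll0$.

Suppose that all the $d_j$ are inner on such a subgroup $A$. Then there is a $u\in P\otimes_{\Q G_1}\Lambda_+$ with $\lambda_+(a-1)=u(a-1)$ for all $a\in A$. By (a), any two elements $a-1$ and $b-1$ with $a,b\in A$ are then dependent in $I\otimes_{\Q G}\D(G)$. So $A$ is abelian by lemma \ref{lemindep}, and hence cyclic. We use this observation twice.

First, if $A$ had one end, then $H^1(A;P_j)=0$ for all $j$, and $A$ would be cyclic. This is absurd. By Stallings' theorem on ends \cite{St68} and Grushko's theorem, $K$ is locally free. Hence finitely generated submodules of free $\Q K$-modules are free.

The kernel of $\lambda_+-\lambda_-:I\to\prod P_j$ is $P$. Indeed, if $\lambda_+(v)=\lambda_-(v)$, then this is an element $p\in P$. So $v-p$ vanishes in $I\otimes_{\Q G_1}\Lambda_+$, and therefore in $\Q G$. Thus homomorphisms to $\Q K$ separate the elements of $T$.

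By theorem \ref{thmkielak}(2), $T$ is finitely generated over $\Q K$. So these homomorphisms span a finite-dimensional space over $\D(K)$, and finitely many of them already embed $T$ in a free module. Hence $T$ is free over $\Q K$, and so is $I\cong P\oplus T$. This means that $K$ has rational cohomological dimension at most one. Being torsion-free, $K$ is free \cite{D79}.

Second, suppose that $g\in t^rK$ with $r\ne0$ normalizes a nontrivial finitely generated subgroup $A\subset K$. The derivation $d=\lambda_+(\,\cdot-1)$ satisfies
\[ d(g^{-1}ag)=d(a)g-d(g)(g^{-1}ag-1). \]
So $d_j$ is inner on $A$ if and only if $d_{j+r}$ is. Hence all the $d_j$ are inner on $A$, and $A$ is cyclic. Then $A$ and $g^2$ generate $\Z^2$, which is impossible because centralizers are cyclic.
\end{proof}

\subsection{Proof of theorem \ref{thmstructure}}

(1) and (2). Suppose we are given finitely many square matrices that are invertible over $\D(G)$, and finitely many complexes as in (2). The complexes are acyclic over $\D(G)$ by (b). Apply theorem \ref{thmkielak} to the direct sum of all of these and $\sigma$. The resulting fibre $K$ is good by proposition \ref{propgood}. Over $\Q K$, the cokernels, their direct summands and the homology modules are finitely presented. By lemma \ref{lemfree} they are free.

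Conversely, let $N$ be finitely generated and free over a fibre $K$. Over $\Q G_1$ it is presented by a matrix $t-a$, with $a$ invertible over $\Q K$. This matrix is invertible over $\Lambda_\pm$, and hence over $\D(G_1)$. The module $N$ is a direct summand of $N\otimes_{\Q G_1}\Q G$, so it is torsion. Closure under kernels, cokernels and extensions now follows from lemma \ref{lemfree}.

To prove finite length, let $N$ be finitely generated and free over a good fibre $K$, and let $N'$ be a torsion quotient. Over some subgroup $G_2\subset G_1$ of finite index, $N'$ has a square presentation matrix. Consider the Novikov rings of the fibre $K\cap G_2$. Tensoring with them kills $N$, and hence $N'$. So the matrix is invertible over them. By theorem \ref{thmkielak}(2), $N'$ is finitely presented over $\Q[K\cap G_2]$, hence over $\Q K$, and hence it is free over $\Q K$. Thus the rank of $N$ over $\Q K$ bounds its length.

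(3) By proposition \ref{propgood} and (1), $T=I/P$ is torsion. So $I$ has a finitely generated projective resolution of length one.

(4) Let $H$ be full, and choose the free full subgroup $F$ inside $H$. Then $T(H,G)$ is the quotient of $T(F,G)$ by $T(F,H)\up G$, so it is torsion.

Conversely, let $T(H,G)$ be torsion and put $Y=H\bs G$. Then $\Q[Y]$ is finitely presented, so $H$ is finitely generated. It remains to show that $H_2(G,H;\Z)=H_1(G;\tZ[Y])$ vanishes.

A finitely generated projective module has the same dimension over $\Q$ as over $\D(G)$, by (b) applied to the module and to a complement. Hence $\dim H_1(G;\tQ[Y])=\dim H_0(G;\tQ[Y])=0$. To exclude $p$-torsion, it suffices to show that $H_2(G;\widetilde k[Y])=0$ for $k=\mathbb F_p$.

Let $\tQ[Y]$ be finitely generated and free over a good fibre $K$. The $K$-translates of finitely many generating differences are the edges of a connected graph on $Y$. For any field $k$, the homomorphisms $\widetilde k[Y]\to kK$ correspond to the functions $Y\to k$, modulo constants, that change along only finitely many edges. The level sets of such a function have finite coboundary.

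The case $k=\Q$ shows that the sets with finite coboundary separate the points of $Y$. They form a Boolean algebra. So for every $k$, homomorphisms to $kK$ separate the elements of $\widetilde k[Y]$. As in proposition \ref{propgood}, it follows that $\widetilde k[Y]$ is free over $kK$. Therefore $H_2(G_1;\widetilde k[Y])=0$. By Serre's theorem, $G$ has cohomological dimension at most two, so the transfer to $G_1$ is injective on $H_2$. This proves (4).

(5) A nontrivial finitely generated normal subgroup of a free group has finite index. So every fibre of a free group is good, and the claim follows from theorem \ref{thmkielak} and lemma \ref{lemfree}. \qed

\end{document}
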